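\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\wh}{\widehat}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\Box$\medskip}

\title{Local Solutions of Quadratic Programs\\ with Few Negative Eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Nonconvex quadratic programs with a bounded number of negative eigenvalues admit
polynomial approximation schemes. This paper determines whether an exact stationary
point or local minimizer of such a program can be found in polynomial time.
With one negative eigenvalue, both can. With two, finding a stationary point is
CLS-complete, hence as hard as for arbitrary quadratic programs. This holds over a
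box, over a simplex, and for the concave objective $c^Tx-x_1^2-x_2^2$ over a polytope.
For the latter objective, finding a local minimizer is PLS-complete.
Our starting point is the device of fixing the coordinates along the negative
eigenvectors, which leaves a convex program with a piecewise linear-quadratic value
function. We show that such value functions can imitate any function on an
exponentially large grid that is given by a Boolean circuit. We also discuss
copositivity testing, bilinear programs and sparse regression.

\medskip\noindent{\bf Keywords} quadratic programming $\cdot$ piecewise
linear-quadratic value functions $\cdot$ stationary points $\cdot$ local search
$\cdot$ matrix copositivity

\smallskip\noindent{\bf Mathematics Subject Classification} 90C20 $\cdot$ 90C26
$\cdot$ 68Q17
\end{abstract}

\section{Introduction}

The number $\nu$ of negative eigenvalues of the Hessian is the standard measure of
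how far a quadratic program (QP) is from being convex. Its effect on global
optimization over a polytope has been understood since the early 1990s.
The problem is polynomially solvable for $\nu=0$ \cite{KTK80} and NP-hard for
$\nu=1$ \cite{PV91}. For every fixed $\nu$ it can be approximated in time polynomial
in the input size and in the reciprocal of the relative error \cite{Vavasis92}.

Most practical algorithms aim only at a stationary point or a local minimizer.
Pardalos and Vavasis \cite{PV92} asked for the complexity of local solutions, and
the answers for unrestricted $\nu$ are recent. Ahmadi and Zhang \cite{AZ22} proved
that finding a local minimizer is NP-hard. Fearnley, Goldberg, Hollender and Savani
\cite{FGHS24} proved that finding a stationary point is complete for the class CLS
of \cite{DP11}, even over a box. Ghosh and Hollender \cite{GH24} transferred this
result to the simplex. None of these reductions bounds $\nu$. They leave open whether
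local solutions can be found in polynomial time when $\nu$ is fixed, and we are not
aware of a later answer. This paper settles the question as follows.

\begin{center}
\begin{tabular}{lcc}
\hline
task & $\nu\le1$ & $\nu\le2$\\
\hline
stationary point & polynomial & CLS-complete\\
local minimizer, concave objective & polynomial & PLS-complete\\
local minimizer, general objective & polynomial & NP-hard\\
\hline
\end{tabular}
\end{center}

\noindent The two completeness results are the main contribution. The ideas behind
them, and their sources, are the following.

\smallskip\noindent$\bullet$
Cui, Chang, Hong and Pang \cite{CCHP} decide the local minimality of a given point
of a piecewise linear-quadratic (PLQ) program by copositivity tests on its pieces.
When $\nu=1$ they perform such a test by fixing the coordinate along the negative
eigenvector, so that only convex programs remain. For $\nu=2$ they point out that
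the same step leads to a parametric convex program. We apply this elimination to a
problem they do not treat, that of \emph{finding} a local solution. It turns a QP
into a PLQ program in $\nu$ variables. For $\nu=1$ this program can be searched by
bisection, much as rank-one bimatrix games can \cite{AGMSS21}.

\smallskip\noindent$\bullet$
For $\nu=2$ we use the elimination in the opposite direction and prescribe the value
function. The obstacle in any reduction to stationarity is that penalties enforcing
Boolean values tend to create unwanted stationary points. If the whole objective has
the form $z-\|t\|^2$, with $z$ and $t\in\R^2$ linear in the variables, then a
stationary point is globally optimal among the points with the same $t$. Only the
value function then needs to be controlled. The argument does not use \cite{FGHS24},
so it also gives a new proof of the hardness theorem of that paper.

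\smallskip\noindent$\bullet$
The ingredients of the construction are classical. That one concave square can
enforce many binary choices is the insight of \cite{PV91}. Repeated folding of a
parabola appears in \cite{Yarotsky17} and, together with Gray codes, in \cite{BHH22}.
We also use the product inequalities of \cite{McCormick76} and the convex hull
formulation of \cite{Balas98}. Distributing a grid among several copies of a circuit
occurs in \cite{BR21,FGHS24}. Our folds leave gaps between the grid cells. This makes
the penalty on the binary digits exact while the position inside a cell stays free,
and a convex hull of shifted copies then fills the gaps.

\smallskip
The NP-hardness entry of the table follows by homogenizing a hard instance with
$\nu=1$ and arguing as in \cite{AZ22}. We include it to complete the classification.

\section{Preliminaries and Background Results}\label{sec:prelim}

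This section records the facts that we quote. Subsection~\ref{ss:local} concerns
local solutions, Subsection~\ref{ss:search} the search problems from which we reduce,
and Subsection~\ref{ss:poly} polyhedra. All data are rational and written in binary.
The \emph{size} of an object is its encoding length, and $\|\cdot\|$ is the Euclidean
norm.

\subsection{Stationary points and local minimizers}\label{ss:local}

We consider
\begin{equation}\label{eq:qp}
\operatorname*{minimize}_{x\in P}\ q(x)\triangleq\tfrac12x^TQx+c^Tx,
\end{equation}
where $Q$ is symmetric with $\nu(Q)$ negative eigenvalues and
$P=\{x\mid Ax\ge b\}$ is nonempty and bounded. For $\eta\ge0$, a point $\bar x\in P$
is \emph{$\eta$-stationary} if
\[
\nabla q(\bar x)^T(x-\bar x)\ge-\eta\qquad\text{for all }x\in P.
\]
It is \emph{stationary}, or a KKT point, if this holds with $\eta=0$. The
\emph{critical cone} at a stationary point $\bar x$ is generated by the vectors
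$x-\bar x$ with $x\in P$ and $\nabla q(\bar x)^T(x-\bar x)=0$.

\begin{proposition}[\cite{Majthay71,Contesse80}; see also \cite{CCHP}]
\label{pr:second}\rm
A point of $P$ is a local minimizer of \eqref{eq:qp} if and only if it is stationary
and $v^TQv\ge0$ for all $v$ in its critical cone.
\end{proposition}

\subsection{Total search problems}\label{ss:search}

The class PLS \cite{JPY88} consists of the search problems that reduce to finding a
local optimum of an integer cost, where a starting solution, the cost, and an
improving neighbor (if there is one) are computable in polynomial time. The class
CLS equals $\mathrm{PPAD}\cap\mathrm{PLS}$ \cite{FGHS23}.

Call $x\in P$ a \emph{$\kappa$-KKT point} of a differentiable function $f$ if
$-\nabla f(x)$ is within distance $\kappa$ of the normal cone of $P$ at $x$.

\begin{proposition}[\cite{FGHS23}]\label{pr:cls}\rm
Suppose we are given a polytope $P$, numbers $L\ge1\ge\kappa>0$, and well-behaved
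arithmetic circuits for $f$ and $\nabla f$, with the promise that $f$ is continuously
differentiable and that $f$ and $\nabla f$ are $L$-Lipschitz on $P$. Finding a
$\kappa$-KKT point is in CLS, and it is CLS-hard even for $P=[0,1]^2$.
\end{proposition}

We need two properties of well-behaved circuits: they can express quadratic
polynomials, and they can be evaluated exactly at rational points in polynomial time.

\begin{proposition}[\cite{Morioka01}]\label{pr:iter}\rm
Let a Boolean circuit compute $S:\{0,\dots,N\}\to\{0,\dots,N\}$ with $S(i)\ge i$ for
all $i$ and $S(0)>0$. Call $i$ \emph{active} if $S(i)>i$. Finding an active $j$ such
that $S(j)$ is not active is PLS-complete.
\end{proposition}

This is the problem {\sc Iter}. Its usual form also accepts any $i$ with $S(i)<i$ as
a solution, and reduces to the form above on replacing $S(i)$ by $\max(S(i),i)$.
By adding inactive nodes we may assume that $N\ge4$ is a power of two.

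\subsection{Polyhedral facts}\label{ss:poly}

Convex QPs can be solved exactly in polynomial time \cite{KTK80}. We also use the
following standard facts, for which see \cite{Schrijver86}.

\smallskip\noindent$\bullet$ A solvable linear program has an optimal solution of
polynomial size.

\smallskip\noindent$\bullet$ An open interval of length less than $K^{-2}$ contains
at most one rational with denominator at most $K$. Continued fractions find it, or
show that there is none, in polynomial time.

\smallskip\noindent$\bullet$ (Hoffman's bound.) For a nonempty
$Z=\{x\ge0\mid Cx=d\}$ one can compute in polynomial time a number $H$ such that
$\operatorname{dist}(x,Z)\le H\|Cx-d\|$ for all $x\ge0$.

\section{One Negative Eigenvalue}

Let $\nu(Q)=1$. Symmetric Gaussian elimination gives, in polynomial time, a rational
decomposition $q(x)=q_0(x)-\gamma(a^Tx)^2$ with $q_0$ convex and $\gamma>0$.
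Let $I=\{a^Tx\mid x\in P\}$ and
\[
\varphi(t)\triangleq\min\{q(x)\mid x\in P,\ a^Tx=t\},
\]
with $\varphi=+\infty$ outside $I$. Each value of $\varphi$ is obtained from one
convex QP. The function is PLQ, possibly with exponentially many pieces, but every
piece has a short description.

\begin{lemma}\label{lm:pieces}\rm
There is a finite set $\mathcal B$ of rationals of polynomially bounded size,
containing the endpoints of $I$, such that $\varphi$ is monotone on every closed
subinterval of $I$ whose interior misses $\mathcal B$.
\end{lemma}
\pf For a set $J$ of rows of $A$, consider the linear system in $(t,x,\lambda,\mu)$
\[
x\in P,\quad a^Tx=t,\quad A_Jx=b_J,\quad
\nabla q_0(x)=A_J^T\lambda+\mu a,\quad\lambda\ge0 .
\]
Every solution satisfies $q(x)=\varphi(t)$, by convexity of $q_0$. The values of $t$
that occur form a compact interval $I_J$, possibly empty, and these intervals cover
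$I$. The endpoints of $I_J$ are attained at solutions of polynomial size.
Interpolating linearly between two such solutions shows that $\varphi$ agrees on
$I_J$ with a polynomial of degree at most two whose coefficients have polynomial size.

Let $\mathcal B$ consist of the endpoints of all $I_J$ and the critical points of
those polynomials that have degree two. A closed subinterval of $I$ whose interior
misses $\mathcal B$ lies in one $I_J$, and $\varphi$ is monotone on it. \eop

\begin{theorem}\label{th:one}\rm
If $\nu(Q)\le1$, a local minimizer of \eqref{eq:qp} can be computed in polynomial time.
\end{theorem}
\pf We may assume $\nu(Q)=1$. Let $K$ be an integer of polynomial size that bounds
the denominators in $\mathcal B$. We maintain $\tau\in I$ and $h>0$ with
$\varphi(\tau)\le\varphi(\tau\pm h)$. Initially $\tau$ is an endpoint of $I$ and $h$
exceeds the length of $I$. In each step we replace $\tau$ by the best of $\tau$ and
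$\tau\pm h/2$, and then halve $h$. This preserves the invariant.

After polynomially many steps $2h<K^{-2}$. The interval $(\tau-h,\tau+h)$ then
contains at most one rational $p$ with denominator at most $K$. Let $t^*$ be the
better of $\tau$ and $p$, or $t^*=\tau$ if there is no such $p$.
By Lemma~\ref{lm:pieces}, the minimum of $\varphi$ on $[\tau-h,\tau+h]$ is attained
at $\tau-h$, $\tau+h$ or $p$. By the invariant it is therefore attained at the
interior point $t^*$.

Compute $x^*\in P$ with $a^Tx^*=t^*$ and $q(x^*)=\varphi(t^*)$. For all $x\in P$
near $x^*$ we have $q(x)\ge\varphi(a^Tx)\ge q(x^*)$. \eop

\section{Polyhedral Representation of Grid Functions}\label{sec:rep}

We now show that the value function left by the elimination can be prescribed almost
freely. Let $r\in\{1,2\}$, $N=2^{m+1}$ with $m\ge1$, and $M=2^B$.
A \emph{grid function} is a map
\[
g:\{0,\dots,N\}^r\to\{0,\dots,M-1\}
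\]
given by a Boolean circuit. A \emph{cell} is a unit cube of the grid. We extend $g$
to $[0,N]^r$ by setting, on each cell,
\begin{equation}\label{eq:ext}
\wh g(t)\triangleq\min\Big\{\sum_v\mu_v\,g(v)\ \Big|\ \mu\ge0,\ \sum_v\mu_v=1,\
\sum_v\mu_vv=t\Big\},
\end{equation}
where $v$ runs over the corners of the cell. The definitions agree on common faces,
and $\wh g$ is convex on each cell.

For $r=2$ the feasible $\mu$ form a segment. Its ends are the barycentric coordinates
of $t$ in the two triangulations of the square, and which end is optimal does not
depend on $t$. Thus $\wh g$ is the linear interpolant of $g$ on one of these
triangulations. In particular, for $r=1,2$:
\begin{equation}\label{eq:slope}
\begin{array}{l}
\text{every slope of $\wh g$ in the direction $e_j$ within a cell equals}\\
\text{$g(v+e_j)-g(v)$ for some edge $[v,v+e_j]$ of that cell.}
\end{array}
\end{equation}
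Hence $0\le\wh g\le M$ and $|\wh g(t)-\wh g(t')|\le M\|t-t'\|_1$.

\medskip\noindent{\bf Folding with gaps.}
Put $L_i=2^{i+1}-1$, so that $L_0=1$, $L_i=2L_{i-1}+1$ and $L_m=N-1$.
For $\beta\in\{0,1\}^m$ and $\sigma\in[0,1]$ define $\theta_\beta(\sigma)=\wh s_m$ by
\[
\wh s_0=\sigma,\qquad
\wh s_i=\begin{cases}\wh s_{i-1}&\text{if }\beta_i=0,\\
L_i-\wh s_{i-1}&\text{if }\beta_i=1.\end{cases}
\]
By induction on $m$, each $\theta_\beta$ is an affine isometry of $[0,1]$ onto one of
the intervals $[2k,2k+1]$ with $0\le k<2^m$, and all these intervals occur.
For $\beta\in[0,1]^m$ we write $\wh\beta$ for a nearest point of $\{0,1\}^m$.

\begin{lemma}\label{lm:fold}\rm
One can construct, in time polynomial in $m$, a polytope $F_m$ and linear functions
$\sigma\in[0,1]$, $s\in[0,N-1]$, $\beta\in[0,1]^m$ and $\omega$ on it with the
following properties.

\smallskip\noindent(a) Throughout $F_m$,
\[
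\omega+\sigma^2-s^2\ge\tfrac12\|\beta-\wh\beta\|_1
\qquad\text{and}\qquad
|s-\theta_{\wh\beta}(\sigma)|\le N\|\beta-\wh\beta\|_1 .
\]
(b) Every pair $(\beta,\sigma)\in\{0,1\}^m\times[0,1]$ is attained at a point with
$s=\theta_\beta(\sigma)$ and $\omega+\sigma^2=s^2$.
\end{lemma}
\pf For each $i=1,\dots,m$ take a probability vector $\alpha\in\R^4$ of variables.
Suppressing the index $i$ and writing $L=L_{i-1}$, put
\[
X=(0,\ L,\ L+1,\ 2L+1),\qquad Y=(0,\ L,\ L,\ 0),
\]
and impose the linear equations
\[
s_i=\sum_j\alpha_jX_j,\qquad s_{i-1}=\sum_j\alpha_jY_j,\qquad
\beta_i=\alpha_3+\alpha_4,\qquad\omega_i=\sum_j\alpha_j(X_j^2-Y_j^2).
\]
These constraints define $F_m$. Set $\sigma=s_0$, $s=s_m$ and
$\omega=\sum_i\omega_i$.

The difference of the variances of $X$ and $Y$ under $\alpha$ is
\begin{equation}\label{eq:var}
\omega_i+s_{i-1}^2-s_i^2
=\sum_{j<k}\alpha_j\alpha_k\big[(X_j-X_k)^2-(Y_j-Y_k)^2\big].
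\end{equation}
The bracket vanishes for the pairs $(1,2)$ and $(3,4)$. For the pairs $(1,3)$,
$(1,4)$, $(2,3)$, $(2,4)$ it equals $2L+1$, $(2L+1)^2$, $1$, $2L+1$.
So \eqref{eq:var} is at least $\beta_i(1-\beta_i)\ge\frac12|\beta_i-\wh\beta_i|$.
Summing over $i$ gives the first inequality in (a).

Next,
\[
s_i-s_{i-1}=\alpha_3+L_i\alpha_4\in[0,L_i\beta_i],\qquad
(L_i-s_{i-1})-s_i=L_i\alpha_1+\alpha_2\in[0,L_i(1-\beta_i)].
\]
If $\wh s_i$ is the sequence that defines $\theta_{\wh\beta}(\sigma)$, it follows that
$|s_i-\wh s_i|\le|s_{i-1}-\wh s_{i-1}|+N|\beta_i-\wh\beta_i|$.
This gives the second inequality.

For (b), proceed by increasing $i$. With $\xi=s_{i-1}/L\in[0,1]$, choose
$\alpha=(1-\xi,\xi,0,0)$ if $\beta_i=0$, and $\alpha=(0,0,\xi,1-\xi)$ if $\beta_i=1$.
Then $s_i=\wh s_i$ and \eqref{eq:var} vanishes. \eop

The same polytope lets us replace the remaining convex term $\sigma^2$ by a linear one.

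\begin{lemma}\label{lm:parabola}\rm
For rational $\eta>0$ one can construct, in time polynomial in the size of $\eta$, a
polytope $E_\eta$ with linear functions $\sigma\in[0,1]$ and $\chi\ge\sigma^2$, such
that every $\sigma\in[0,1]$ is attained at a point with $\chi\le\sigma^2+\eta$.
\end{lemma}
\pf Take the least $k\ge1$ with $4L_k^2\ge1/\eta$, and denote the functions on $F_k$
by $\sigma',s',\omega'$. Since $\sigma'\ge\sigma'^2$, we have
$\omega'+\sigma'\ge s'^2$ on $F_k$. By Lemma~\ref{lm:fold}(b) with
$\sigma'\in\{0,1\}$, equality is attained for every integer $s'\in[0,L_k]$.
Interpolating between consecutive integers attains every $s'\in[0,L_k]$ with
$\omega'+\sigma'\le s'^2+\frac14$. Put $E_\eta=F_k$, $\sigma=s'/L_k$ and
$\chi=(\omega'+\sigma')/L_k^2$. \eop

The next result says that the convex envelope of $\|t\|^2+\varepsilon\wh g(t)$ is, up
to an error $\eta$, the value function of a small linear program. It is essential
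that $\eta$ may be chosen after $\varepsilon$, and much smaller.

\begin{theorem}\label{th:rep}\rm
From a grid function $g$ one can compute in polynomial time a rational
$\varepsilon_0>0$ with the following property. For all rationals
$\varepsilon\in(0,\varepsilon_0]$ and $\eta>0$ one can construct in polynomial time a
polytope $Z$, whose coordinates include $t\in[0,N]^r$ and $z\in\R$, such that its
projection $\Pi$ to the $(t,z)$-space satisfies:

\smallskip\noindent(R1) every point of $\Pi$ is a convex combination of points
$(t,z)\in\Pi$ with $z\ge\|t\|^2+\varepsilon\wh g(t)$;

\smallskip\noindent(R2) for every $t\in[0,N]^r$ there is a point $(t,z)\in\Pi$ with
$z\le\|t\|^2+\varepsilon\wh g(t)+\eta$.
\end{theorem}
\pf For each $a\in\{0,1\}^r$ we build a polytope $Z_a$ that is responsible for the
cells whose least corner is congruent to $a$ modulo $2$.

\emph{Position.} For $j=1,\dots,r$ take a copy of $F_m$ with functions
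$\sigma_j,s_j,\beta^j,\omega_j$. Take also a copy of $E_{\eta/r}$ with the same
$\sigma_j$ and with the function $\chi_j$. Put $\beta=(\beta^1,\dots,\beta^r)$ and
\[
t_j=a_j+s_j,\qquad w=\sum_j\big(\omega_j+\chi_j+2a_js_j+a_j^2\big).
\]
Add weights $\mu_u\ge0$, $u\in\{0,1\}^r$, with $\sum_u\mu_u=1$ and
$\sum_u\mu_uu=\sigma$.

\emph{Values.} For Boolean $\beta$ put
$v_u(\beta)=a+(\theta_{\beta^j}(u_j))_{j=1}^r$. These points are the corners of a
cell. Construct a circuit of AND and NOT gates that maps $\beta$ to the binary digits
$y_{u,0},\dots,y_{u,B-1}$ of $g(v_u(\beta))$ for all $u$. Let $\Gamma$ bound the
number of its gates for all $a$. Give each gate a variable $y\in[0,1]$, subject to
\[
y=1-y'\quad\text{(NOT)},\qquad
y\le y',\quad y\le y'',\quad y\ge y'+y''-1\quad\text{(AND)},
\]
where $y',y''$ are the variables of its inputs. The inputs of the circuit are the
functions $\beta^j_i$. Finally add variables $\pi_{u,l}\in[0,1]$ with
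$\pi_{u,l}\ge\mu_u+y_{u,l}-1$, and put
\[
G=\sum_{u}\sum_{l=0}^{B-1}2^l\pi_{u,l},\qquad z=w+\varepsilon G .
\]
This defines $Z_a$. We take
\[
\Lambda=M(2^{r+\Gamma}+N),\qquad\varepsilon_0=\frac1{2\Lambda},
\]
which do not depend on $\eta$.

\emph{Lower bound on $Z_a$.} Fix a point of $Z_a$ and let
$\delta=\|\beta-\wh\beta\|_1$. Lemmas~\ref{lm:fold} and \ref{lm:parabola} give
\begin{equation}\label{eq:pen}
w-\|t\|^2\ge\delta/2,\qquad\|t-\wh t\,\|_1\le N\delta,
\qquad\text{where }\ \wh t\triangleq\sum_u\mu_uv_u(\wh\beta).
\end{equation}
Here we used that the maps $\theta_{\wh\beta^j}$ are affine. Let $\wh y$ denote the
Boolean value of a gate on the input $\wh\beta$. The gate constraints bound
$|y-\wh y|$ by the sum of the corresponding errors of the inputs of the gate.
So all errors are at most $2^\Gamma\delta$. Considering the cases
$\wh y_{u,l}=0$ and $\wh y_{u,l}=1$, we obtain
$\pi_{u,l}\ge\mu_u\wh y_{u,l}-2^\Gamma\delta$. By \eqref{eq:ext} and \eqref{eq:pen},
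\[
G\ \ge\ \sum_u\mu_ug(v_u(\wh\beta))-2^{r+\Gamma}M\delta
\ \ge\ \wh g(\wh t\,)-2^{r+\Gamma}M\delta\ \ge\ \wh g(t)-\Lambda\delta .
\]
Since $\varepsilon\Lambda\le\frac12$, we conclude that
\begin{equation}\label{eq:lower}
z\ge\|t\|^2+\varepsilon\wh g(t)\qquad\text{on }Z_a .
\end{equation}

\emph{Upper bound.} Given $t\in[0,N]^r$, choose a cell that contains it, and let $a$
be the parity of its least corner. There are a Boolean $\beta$ and a
$\sigma\in[0,1]^r$ such that the $v_u(\beta)$ are the corners of this cell and
$t_j=a_j+\theta_{\beta^j}(\sigma_j)$. Use the points supplied by
Lemma~\ref{lm:fold}(b) and Lemma~\ref{lm:parabola}, weights $\mu$ that are optimal in
\eqref{eq:ext}, the Boolean values of the gates, and $\pi_{u,l}=\mu_uy_{u,l}$.
This is a point of $Z_a$ with $w\le\|t\|^2+\eta$ and $G=\wh g(t)$.

\emph{Convex hull.} Include $t$ and $z$ among the coordinates of $Z_a$, and write
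$Z_a=\{x\mid A_ax\ge b_a\}$. Following \cite{Balas98}, define $Z$ by
\[
A_ax^a\ge\lambda_ab_a,\quad\lambda_a\ge0\quad(a\in\{0,1\}^r),\qquad
\sum_a\lambda_a=1,
\]
with $(t,z)$ equal to the sum of the $(t,z)$-parts of the vectors $x^a$. The $Z_a$
are nonempty and bounded. Hence $Z$ is a polytope, and $\Pi$ is the convex hull of
the projections of the $Z_a$. Now (R1) follows from \eqref{eq:lower}, and (R2) from
the upper bound. \eop

\section{Two Negative Eigenvalues}\label{sec:two}

Let $g$ be a grid function with $r=2$. Apply Theorem~\ref{th:rep} with
\begin{equation}\label{eq:par}
\varepsilon=\min\Big\{\varepsilon_0,\ \frac1{6M^2}\Big\},\qquad
\eta=\frac{\varepsilon^3}{128},
\end{equation}
and consider the concave program
\begin{equation}\label{eq:hard}
\operatorname*{minimize}_{x\in Z}\ q(x)=z-t_1^2-t_2^2 .
\end{equation}
Both hardness results follow from one inequality.

\begin{lemma}\label{lm:key}\rm
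Let $\bar x$ be an $\eta$-stationary point of \eqref{eq:hard}, with coordinates
$(\bar t,\bar z)$. There are finitely many points $t^k\in[0,N]^2$ and weights
$\lambda_k>0$, with $\sum_k\lambda_k=1$ and $\sum_k\lambda_kt^k=\bar t$, such that
\begin{equation}\label{eq:key}
\sum_k\lambda_k\big[\varepsilon\wh g(t^k)+\|t^k-\bar t\|^2\big]
\ \le\ \varepsilon\wh g(t)+\|t-\bar t\|^2+2\eta
\qquad\text{for all }t\in[0,N]^2 .
\end{equation}
If $\bar x$ is a local minimizer, then $t^k=\bar t$ for all $k$.
\end{lemma}
\pf Write $(\bar t,\bar z)=\sum_k\lambda_k(t^k,z^k)$ as in (R1). Since
$\sum_k\lambda_k\|t^k\|^2-\|\bar t\|^2=\sum_k\lambda_k\|t^k-\bar t\|^2$, the left
side of \eqref{eq:key} is at most $q(\bar x)$. For $x\in Z$ with coordinates $(t,z)$,
\[
-\eta\le\nabla q(\bar x)^T(x-\bar x)=q(x)+\|t-\bar t\|^2-q(\bar x).
\]
Choosing $x$ by (R2) shows that $q(\bar x)$ is at most the right side of
\eqref{eq:key}.

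Now let $\bar x$ be a local minimizer, and let $x^k\in Z$ project to $(t^k,z^k)$.
The numbers $\nabla q(\bar x)^T(x^k-\bar x)$ are nonnegative. They depend only on
$(t^k,z^k)$, so their $\lambda$-average is zero. Hence each $x^k-\bar x$ lies in the
critical cone, and Proposition~\ref{pr:second} gives $-2\|t^k-\bar t\|^2\ge0$. \eop

\subsection{Stationary points}

\begin{theorem}\label{th:cls}\rm
Finding a stationary point of \eqref{eq:qp} with $\nu(Q)\le2$ is CLS-complete.
Hardness holds for the objective $c^Tx-x_1^2-x_2^2$, and already for finding an
$\eta$-stationary point of \eqref{eq:hard}.
\end{theorem}
\pf \emph{Membership.} This is known for all $Q$ \cite{FGHS24}, and we recall the
argument. Find a $\kappa$-KKT point of $q$ by Proposition~\ref{pr:cls}, and let $J$
be its set of active rows. The linear program
\[
\min\big\{\|\nabla q(x)-A_J^T\lambda\|_\infty\ \big|\ x\in P,\ A_Jx=b_J,\
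\lambda\ge0\big\}
\]
has value at most $\kappa$. This value is a rational whose size is polynomially
bounded, uniformly in $J$. For a suitable $\kappa$ of polynomial size it is therefore
zero, and an optimal $x$ is stationary.

\emph{Hardness.} Let $f,L,\kappa$ be an instance of Proposition~\ref{pr:cls} on
$[0,1]^2$. Let $N$ be the least power of two with $N\ge16L/\kappa$, and put
\[
g(v)=\big\lfloor N^2\big(f(v/N)-f(0)+2L\big)\big\rfloor .
\]
These integers lie in $[0,4LN^2]$ and are computable in polynomial time. So $g$ is a
grid function, with a circuit that can be built in polynomial time.
Let $\bar x$ be $\eta$-stationary for \eqref{eq:hard}, take $t^k,\lambda_k$ from
Lemma~\ref{lm:key}, and put $\gamma_j=\partial_jf(\bar t/N)$. We claim that for
$j=1,2$,
\begin{equation}\label{eq:claim}
\bar t_j\ge2\ \Rightarrow\ N\gamma_j\le8L,\qquad\qquad
\bar t_j\le N-2\ \Rightarrow\ N\gamma_j\ge-8L .
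\end{equation}

Suppose that $\bar t_j\ge2$ and $N\gamma_j>8L$. A cell that meets the set
$\{t\mid\|t-\bar t\|_\infty\le2\}$ lies within distance $3\sqrt2<5$ of $\bar t$.
By the mean value theorem, each of its edges in the direction $e_j$ satisfies
\[
g(v+e_j)-g(v)\ge N\gamma_j-5L-1\ge2 .
\]
By \eqref{eq:slope}, all slopes of $\wh g$ in the direction $e_j$ on that set are at
least $2$.

Let $\lambda^*$ be the total weight of the indices with $\|t^k-\bar t\|>1$.
Inequality \eqref{eq:key} with $t=\bar t$ gives
$\lambda^*\le\varepsilon M+2\eta\le2\varepsilon M$. So $(M+2)\lambda^*\le1$ by
\eqref{eq:par}.

Put $h=\varepsilon/2$, and let $p^k$ be the projection of $t^k-he_j$ onto $[0,N]^2$.
If $\|t^k-\bar t\|\le1$, then $p^k=t^k-he_j$ and $\wh g(p^k)\le\wh g(t^k)-2h$.
For the other indices $\wh g(p^k)\le\wh g(t^k)+Mh$. Therefore
\[
\sum_k\lambda_k\big[\wh g(p^k)-\wh g(t^k)\big]\le-2h+(M+2)\lambda^*h\le-h .
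\]
Since the projection is nonexpansive and $\sum_k\lambda_k(t^k-\bar t)=0$,
\[
\sum_k\lambda_k\|p^k-\bar t\|^2\le\sum_k\lambda_k\|t^k-he_j-\bar t\|^2
=\sum_k\lambda_k\|t^k-\bar t\|^2+h^2 .
\]
Averaging \eqref{eq:key} over $t=p^k$ with the weights $\lambda_k$ now yields
\[
0\le-\varepsilon h+h^2+2\eta=-\frac{\varepsilon^2}4+\frac{\varepsilon^3}{64}<0 .
\]
This contradiction proves the first implication in \eqref{eq:claim}. The second
follows in the same way with $t^k+he_j$.

Define $y\in[0,1]^2$ by $y_j=0$ if $\bar t_j<2$, by $y_j=1$ if $\bar t_j>N-2$, and by
$y_j=\bar t_j/N$ otherwise. Then $\|y-\bar t/N\|<3/N$, so \eqref{eq:claim} gives
\[
y_j>0\ \Rightarrow\ \partial_jf(y)\le\frac{11L}N,\qquad\qquad
y_j<1\ \Rightarrow\ \partial_jf(y)\ge-\frac{11L}N .
\]
Since $11\sqrt2\,L/N\le\kappa$, the point $y$ is a $\kappa$-KKT point of $f$. \eop

\subsection{Local minimizers}

A \emph{grid minimum} of $g$ is a grid point $v$ with $g(v)\le g(v')$ for all grid
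points $v'$ at distance one. The next lemma is essentially the planar embedding of
\cite{HY20,HZ23}.

\begin{lemma}\label{lm:grid}\rm
Finding a grid minimum of an injective grid function with $r=2$ is PLS-hard.
\end{lemma}
\pf Given $S$ as in Proposition~\ref{pr:iter}, let
\[
V=\{(i,j)\mid j\text{ is active and }j\le i\le S(j)\}\ \cup\
\{(i,j)\mid i\text{ is active and }j\le i\}.
\]
Put $g(i,j)=2N-i-j$ on $V$ and $g(i,j)=2N+1+i+j$ elsewhere. Since $(0,0)\in V$,
every point outside $V$ has a neighbor with a smaller coordinate sum, and that
neighbor has a smaller value. So a grid minimum $(i,j)$ lies in $V$, and neither
$(i+1,j)$ nor $(i,j+1)$ lies in $V$.

If $i$ were active, then $(i,j+1)\in V$ in the case $j<i$, and $(i+1,j)\in V$ in the
case $j=i$. Hence $i$ is not active. It follows that $j$ is active and $i=S(j)$, so
$j$ solves the instance.

Finally, replace $g(i,j)$ by $(N+1)^2g(i,j)+(N+1)i+j$. This makes $g$ injective and
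creates no new grid minimum. \eop

\begin{theorem}\label{th:pls}\rm
Finding a local minimizer of \eqref{eq:qp} with $q$ concave and $\nu(Q)\le2$ is
PLS-complete. Hardness holds for the objective $c^Tx-x_1^2-x_2^2$.
\end{theorem}
\pf \emph{Membership.} The solutions of the local search are the vertices of $P$.
Their objective values have polynomial size, so scaling and rounding down gives an
integer cost with the same order. At a vertex $\bar x$, minimize
$\nabla q(\bar x)^Tx$ over $P$. If $\bar x$ is not optimal, then by concavity an
optimal vertex has a smaller value of $q$. Otherwise, minimize and maximize each
coordinate of $Qx$ over the optimal face. A vertex $x$ of that face with
$Qx\ne Q\bar x$ satisfies
\[
q(x)-q(\bar x)=\tfrac12(x-\bar x)^TQ(x-\bar x)<0 .
\]
If none is found, then $Q$ vanishes on the critical cone, and $\bar x$ is a local
minimizer by Proposition~\ref{pr:second}.

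\emph{Hardness.} Let $g$ be injective, and let $\bar x$ be a local minimizer of
\eqref{eq:hard}. By Lemma~\ref{lm:key},
\begin{equation}\label{eq:prox}
\varepsilon\wh g(\bar t)\le\varepsilon\wh g(t)+\|t-\bar t\|^2+2\eta
\qquad\text{for all }t\in[0,N]^2 .
\end{equation}
Take a cell that contains $\bar t$, let $v$ be its corner of least value, and put
$d=\|\bar t-v\|_\infty\le1$. We show that $v$ is a grid minimum.

In \eqref{eq:ext} the other corners carry total weight at least $d$, and their values
are at least $g(v)+1$. Hence $\wh g(\bar t)\ge g(v)+d$. By convexity on the cell, the
point $t=\bar t+\frac\varepsilon4(v-\bar t)$ has
$\wh g(t)\le\wh g(\bar t)-\varepsilon d/4$. It also has
$\|t-\bar t\|^2\le\varepsilon^2d/8$. So \eqref{eq:prox} gives
$\varepsilon^2d/8\le2\eta$, that is, $d\le\varepsilon/8$.

Suppose that a neighbor $v'$ of $v$ has $g(v')\le g(v)-1$, and take
$t=v+\frac\varepsilon4(v'-v)$. Then
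\[
\wh g(t)\le g(v)-\frac\varepsilon4\le\wh g(\bar t)-\frac\varepsilon4,\qquad
\|t-\bar t\|^2\le\Big(\frac{3\varepsilon}8\Big)^2+\Big(\frac\varepsilon8\Big)^2
=\frac{10\,\varepsilon^2}{64}.
\]
Now \eqref{eq:prox} gives $0\le(-16+10+\varepsilon)\varepsilon^2/64<0$, which is
impossible. Lemma~\ref{lm:grid} completes the proof. \eop

\begin{remark}\rm
The tolerance $\eta$ in \eqref{eq:par} is exponentially small. Theorems~\ref{th:cls}
and \ref{th:pls} are therefore compatible with the approximation scheme of
\cite{Vavasis92}, whose running time is polynomial in the reciprocal of the error
rather than in its logarithm.
\end{remark}

\section{Box and Simplex Constraints}

The constraints of $Z$ can be moved into a convex penalty, which adds no negative
eigenvalue. Translate the coordinates other than $t$ to make them nonnegative, add
slack variables, divide all variables by a sufficiently large number $R$, and add one
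more slack variable. This puts the polytope of Theorem~\ref{th:rep} in the form
\[
Z=\{x\ge0\mid Cx=d\}\ \subseteq\
\Delta\triangleq\{x\in\R^n\mid x\ge0,\ \mathbf 1^Tx=1\},
\]
where $t_j=Rx_j$ and $z$ is affine in $x$. Such a change of variables does not affect
$\eta$-stationarity.

\begin{lemma}\label{lm:penalty}\rm
Let $X$ be $\Delta$ or $[0,1]^n$, let $q$ be quadratic, and let $\eta>0$. One can
compute in polynomial time a number $\rho>0$ such that
$q_\rho(x)=q(x)+\rho\|Cx-d\|^2$ has the following properties.

\smallskip\noindent(a) $\min_Zq-\eta\le\min_Xq_\rho\le\min_Zq$.

\smallskip\noindent(b) The projection onto $Z$ of a stationary point of $q_\rho$ on
$X$ is $\eta$-stationary for $q$ on $Z$.
\end{lemma}
\pf Let $D\ge1$ bound $\|\nabla q\|$ and $\|\nabla^2q\|$ on $[0,1]^n$, let $H\ge1$ be
a Hoffman bound for $Z$, and put $\rho=2D^2H^2/\eta$. For $\bar x\in X$ let $x'$ be
its projection onto $Z$, and let $\delta=\|C\bar x-d\|$. Then
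$\|x'-\bar x\|\le H\delta$, so
\[
q_\rho(\bar x)\ge q(x')-DH\delta+\rho\delta^2\ge q(x')-\eta .
\]
Together with $Z\subseteq X$, this proves (a).

If $\bar x$ is stationary for $q_\rho$, then
$\nabla q(\bar x)^T(x-\bar x)\ge2\rho\delta^2$ for every $x\in Z$.
Taking $x=x'$ gives $\delta\le DH/(2\rho)$. As $\Delta$ has diameter $\sqrt2$, every
$x\in Z$ satisfies
\[
\nabla q(x')^T(x-x')\ge\nabla q(\bar x)^T(x-\bar x)-3D\|x'-\bar x\|
\ge-\frac{3D^2H^2}{2\rho}\ge-\eta .
\]
This proves (b). \eop

\begin{theorem}\label{th:box}\rm
Finding a stationary point of \eqref{eq:qp} with $\nu(Q)\le2$ is CLS-complete when
$P$ is the unit box, and also when $P$ is the standard simplex.
\end{theorem}
\pf Apply Lemma~\ref{lm:penalty}(b) to \eqref{eq:hard}, with $\eta$ from
\eqref{eq:par}. The Hessian of $q_\rho$ is positive semidefinite on the subspace
$x_1=x_2=0$, so it has at most two negative eigenvalues. The projection onto $Z$ is
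a convex QP. The claim now follows from Theorem~\ref{th:cls}. \eop

\subsection{Testing copositivity: Two negative eigenvalues}

In \cite{CCHP} it is anticipated that the parametric extension of the copositivity
test to two negative eigenvalues takes exponential time. The next result shows that
no method is polynomial unless $\mathrm P=\mathrm{NP}$.

\begin{proposition}\label{pr:np}\rm
For matrices $Q$ with $\nu(Q)\le2$, deciding copositivity on $\R^n_+$ is
co-NP-complete, and finding a local minimizer of $x^TQx$ on $[0,1]^n$ is NP-hard.
\end{proposition}
\pf Membership in co-NP is shown in \cite{MK87}. Given a Boolean formula in $m+1$
variables, take $r=1$. Put $g(v)=0$ if $v<N$ encodes a satisfying assignment, and
$g(v)=1$ otherwise. Apply Theorem~\ref{th:rep} with $\varepsilon=\varepsilon_0$ and
$\eta=\varepsilon/8$, and let $q=z-t^2$. If the formula is satisfiable, then
$\min_Zq\le\varepsilon/8$ by (R2). If it is not, then $\min_Zq\ge\varepsilon$ by (R1).
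By Lemma~\ref{lm:penalty}(a), the minimum of $q_\rho-\varepsilon/2$ on $\Delta$ is
negative in the first case and positive in the second.

On $\Delta$ we can write $z-\varepsilon/2=\zeta^Tx$. Then $q_\rho-\varepsilon/2$
agrees on $\Delta$ with the form
\[
x^TQx\triangleq(\mathbf 1^Tx)(\zeta^Tx)-R^2x_1^2+\rho\|Cx-(\mathbf 1^Tx)d\|^2 .
\]
This form is nonnegative on the subspace $\mathbf 1^Tx=x_1=0$, so $\nu(Q)\le2$.

If the formula is satisfiable, then $Q$ is not copositive, and the origin is not a
local minimizer on the box. Otherwise $Q$ is strictly copositive. Every nonzero point
of the box is then improved by scaling it down, so the origin is the only local
minimizer. Thus any local minimizer decides satisfiability. \eop

\section{Bilinear Programs and Sparse Regression}

A bilinear program minimizes $c^Tx+x^TWy+e^Ty$ over a product of two polytopes. Its
stationary points are the pairs in which each of $x$ and $y$ is optimal given the
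other. Equivalently, they are the Nash equilibria of two players with this common
cost.

\begin{corollary}\rm
A stationary point of a bilinear program can be found in polynomial time if $W$ has
rank at most one. For rank at most two the problem is CLS-complete.
\end{corollary}
\pf The Hessian has exactly $\operatorname{rank}W$ negative eigenvalues. So
Theorem~\ref{th:one} gives the first claim, and Theorem~\ref{th:cls} gives membership
in CLS.

For hardness, start from \eqref{eq:hard} and put $\eta'=(\eta/(3N))^2$. Two scaled
copies of the polytope of Lemma~\ref{lm:parabola} give a polytope $Z'$ with linear
functions $u\in[0,N]^2$ and $\chi\ge\|u\|^2$, in which every $u$ is attained with
$\chi\le\|u\|^2+\eta'$. On $Z\times Z'$ consider
\[
z-2t^Tu+\chi=q(x)+\|t-u\|^2+(\chi-\|u\|^2).
\]
At a stationary pair, optimality of the second block gives
$\|\bar u-\bar t\|^2\le\eta'$. The first block $\bar x$ minimizes $z-2t^T\bar u$ on
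$Z$. Hence for all $x\in Z$,
\[
\nabla q(\bar x)^T(x-\bar x)\ge2(\bar u-\bar t)^T(t-\bar t)
\ge-2\sqrt2\,N\sqrt{\eta'}\ge-\eta ,
\]
and Theorem~\ref{th:cls} applies. \eop

The minimax concave penalty (MCP) of \cite{Zhang10} equals
$\lambda|x|-x^2/(2\gamma)$ for $|x|\le\gamma\lambda$ and is constant beyond that
range. It is one of the PLQ sparsity functions that motivate \cite{CCHP}.

\begin{corollary}\rm
Consider least squares over $[0,1]^n$ with an MCP on two coefficients and a weighted
$\ell_1$-penalty on the others. Finding a stationary point is CLS-hard.
\end{corollary}
\pf Adding a multiple of $\mathbf 1^Tx-1$ to the objective of \eqref{eq:hard} does not
change it on $Z$. Up to a constant, we may therefore take
$q(x)=\sum_i\lambda_ix_i-R^2(x_1^2+x_2^2)$ with all $\lambda_i\ge2R^2$. On $[0,1]$
the terms in $x_1$ and $x_2$ are MCPs with $\gamma=1/(2R^2)$. The proof of
Lemma~\ref{lm:penalty} remains valid for any larger $\rho$, so we may take $\rho$ to
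be a perfect square. Then $q_\rho$ has the required form, and the proof of
Theorem~\ref{th:box} applies. \eop

\subsection{Some open questions}

Two questions are not answered by our reductions.

\smallskip\noindent$\bullet$ The penalty parameter in Theorem~\ref{th:box} is
exponentially large. Does the theorem hold for objectives with polynomially bounded
integer coefficients?

\smallskip\noindent$\bullet$ The polytope $Z$ encodes an arbitrary circuit. Do
Theorems~\ref{th:cls} and \ref{th:pls} hold over network flow polytopes?

\end{document}
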